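\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{fullpage,amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\pd}{\partial}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{On the continuation of stable self-similar blowup for corotational wave maps and equivariant Yang-Mills connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
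\begin{abstract}
We study corotational wave maps into the sphere and equivariant Yang-Mills connections in every energy-supercritical dimension. We prove that the explicit self-similar blowup solutions are stable in the whole spacetime, the future light cone of the singularity included, under perturbations that are small in the scaling critical Sobolev space. The perturbed solution blows up at one point, passes through the singularity in a unique way, and afterwards differs from the self-similar solution by a term that scatters. For smooth, compactly supported perturbations, this continuation is the only corotational weak solution that obeys the local energy inequality, except in the lowest supercritical dimension. There uniqueness fails, and it is restored by requiring differentiability across the Cauchy horizon.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This paper concerns two geometric wave equations on Minkowski spacetime $\RR^{1,n}$. The first is the \emph{wave maps equation}
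\[
\pd^\mu\pd_\mu U+\langle\pd^\mu U,\pd_\mu U\rangle U=0,\qquad U:\RR^{1,n}\to\mathbb S^n .
\]
The second is the \emph{Yang-Mills equation} for an $\mathfrak{so}(n)$-valued connection,
\[
\pd^\mu F_{\mu\nu}+[A^\mu,F_{\mu\nu}]=0,\qquad F_{\mu\nu}=\pd_\mu A_\nu-\pd_\nu A_\mu+[A_\mu,A_\nu].
\]
With $r=|x|$, the corotational, respectively equivariant, ansatz
\[
U=\Big(\frac xr\sin u,\ \cos u\Big),\qquad A_\mu{}^{ij}=\frac{u}{r^2}\,(x^i\delta_\mu{}^j-x^j\delta_\mu{}^i)
\]
reduces both of them to an equation for a profile $u(t,r)$,
\begin{equation}\label{eq}
u_{tt}-u_{rr}-\frac{m-1}{r}u_r+\frac{g(u)}{r^2}=0,\qquad g=G' .
\end{equation}
The parameters, together with an exponent $\ell$ used below, are
\[
\begin{array}{llll}
m=n,&\ell=1,&G(u)=\frac{m-1}{2}\sin^2u&\text{for wave maps},\\[3pt]
m=n-2,&\ell=2,&G(u)=\frac m4u^2(2-u)^2&\text{for Yang-Mills}.
\end{array}
\]
The conserved energy is $\int e(u)r^{m-1}\dd r$, where $e(u)=\frac12(u_t^2+u_r^2)+r^{-2}G(u)$. Equation \eqref{eq} is invariant under $u\mapsto u(\lambda t,\lambda r)$ and the critical Sobolev exponent is $s=m/2$. We assume throughout that $m\ge3$, which is the energy-supercritical range.

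\subsection{Singularity formation and blowup stability}
Self-similar blowup for these models goes back to \cite{Sha,CST}. The solutions
\[
u^*(t,r)=\pi+2\arctan\frac{\sqrt{m-2}\,t}{r}\quad\text{(wave maps)},\qquad
u^*(t,r)=\frac{r^2}{\alpha t^2+\beta r^2}\quad\text{(Yang-Mills)},
\]
with
\[
\beta=\frac{3m-\sqrt{3m(m-2)}}{4(m+1)},\qquad \alpha+\beta=\frac{3m+\sqrt{3m(m-2)}}{12},
\]
were found in \cite{TS,Biz,BB}. We put $u_T^*(t,r)=u^*(t-T,r)$. The associated map and connection are smooth except at the point $(T,0)$. For wave maps, $u_T^*(t,0)$ jumps from $0$ to $2\pi$ at $t=T$.

The stability of this blowup in the backward light cone was first studied by R.~Donninger \cite{D11,D14}. The underlying mode stability was proved in all dimensions in \cite{CDG,GloYM}. I.~Glogi\'c \cite{Glo1,Glo2} obtained stability in the whole space up to the blowup time, in topologies above scaling. At the critical regularity, stability is known in the backward light cone for wave maps with $n=3,4$, by R.~Donninger and D.~Wallauch \cite{DW3,DW4}.

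Regions beyond the blowup time were first reached in \cite{BDS,DO23}. R.~Donninger and M.~Ostermann \cite{DO} treated all dimensions and all regions $\{0<t<T+\kappa|x|\}$ with fixed $\kappa<1$. Their perturbations are compactly supported and small in $H^k\times H^{k-1}$, with $k\ge s+1$ for wave maps and $k\ge s+\frac32$ for Yang-Mills. They left open whether the solution can be meaningfully continued beyond the \emph{Cauchy horizon} $\{t-T=|x|\}$.

\subsection{Statement and discussion of the main results}
We answer this question. Write $u[t]=(u(t,\cdot),u_t(t,\cdot))$ and $d=n+2=m+2\ell$. For $|b|\le\frac12$, let $\HH^b$ be the space of pairs $\ff=(f_1,f_2)$ of functions of $r$ with
\[
\|\ff\|_{\HH^b}=\|r^{-\ell}\ff\|_{\dot H^{s+b}(\RR^d)\times\dot H^{s+b-1}(\RR^d)}<\infty,
\]
and let $\HH=\HH^0$. The norm of $\HH$ is scaling invariant. It is equivalent to the $\dot H^s(\RR^n)\times\dot H^{s-1}(\RR^n)$ norm of the perturbation of the connection, respectively of the wave map in normal coordinates.

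\begin{definition}
A \emph{solution} on an interval $I$ is a function $u$ in $C(I;H^1_\loc(0,\infty))\cap C^1(I;L^2_\loc(0,\infty))$ that satisfies \eqref{eq} for $r>0$ in the sense of distributions. A solution on $[0,\infty)$ is \emph{admissible} if $\int_0^Re(u)r^{m-1}\dd r$ is locally bounded in $t$ for each $R$ and the local energy inequality
\[
\iint\big(e(u)\varphi_t-u_tu_r\varphi_r\big)r^{m-1}\dd r\dd t+\int e(u)\varphi\big|_{t=0}\,r^{m-1}\dd r\ge0
\]
holds for all nonnegative $\varphi\in C^1_c([0,\infty)^2)$.
\end{definition}

The following theorems hold for both models and all $m\ge3$.

\begin{theorem}[Stability through the singularity]\label{T1}
There is a $\delta>0$ such that for every $\ff\in\HH$ with $\|\ff\|_\HH\le\delta$ there is exactly one pair $(T,u)$ of a time $T>0$ and a solution $u$ on $[0,\infty)$ with
\[
u[0]=u_1^*[0]+\ff,\qquad (u-u_T^*)[\,\cdot\,]\in C([0,\infty);\HH).
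\]
It has the following properties.
\begin{enumerate}
\item $|T-1|+\sup_{t\ge0}\|(u-u_T^*)[t]\|_\HH\lesssim\|\ff\|_\HH$. Both $T$ and $(u-u_T^*)[t]$ depend continuously on $\ff$, locally uniformly in $t$.
\item $u-u^*_T$ is continuous on $[0,\infty)^2$ and vanishes at $r=0$. Thus $(T,0)$ is the only discontinuity of $u$, and $u(T+\lambda t,\lambda r)\to u^*(t,r)$ uniformly on bounded sets as $\lambda\to0$.
\item There is a free wave $\phi$ on $\RR^{1,d}$ with $\|(u-u_T^*-r^\ell\phi)[t]\|_\HH\to0$ as $t\to\infty$. Moreover, $\sup_r|u-u_T^*|\to0$ as $t\to\infty$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Regularity]\label{T2}
There is an $a\in(0,\frac18]$ such that the following holds in Theorem \ref{T1}.
\begin{enumerate}
\item If also $\ff\in\HH^a$, then $(u-u_T^*)[\,\cdot\,]\in C([0,\infty);\HH^a)$ and
\[
\sup_{t\ge0}\|(u-u_T^*)[t]\|_{\HH^a}\lesssim\|\ff\|_\HH+\|\ff\|_{\HH^a}.
\]
In particular, $|u-u_T^*|\lesssim_\ff r^a$, and $u$ is $C^1$ across the Cauchy horizon.
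\item If $r^{-\ell}\ff\in C_c^\infty(\RR^d)^2$, then the map $U$, respectively the connection $A_\mu$, is smooth off the cone $\{t-T=|x|\}$, and for all $k\ge0$
\[
\big|\big((t-T)\pd_t+r\pd_r\big)^k(u-u_T^*)\big|\lesssim_{k,\ff}r^a .
\]
\end{enumerate}
\end{theorem}

\begin{theorem}[Uniqueness among weak solutions]\label{T3}
Let $r^{-\ell}\ff\in C_c^\infty(\RR^d)^2$ and $\|\ff\|_\HH\le\delta$. The solution $u$ of Theorem \ref{T1} is admissible.
\begin{enumerate}
\item If $m\ge4$, then $u$ is the only admissible solution with these data.
\item If $m=3$, then there is a second admissible solution with these data. However, $u$ is the only one that is differentiable at some point with $t-T=r>0$.
\end{enumerate}
\end{theorem}

\begin{remark}
Theorem \ref{T1} removes from the main results of \cite{DO} the restriction on the spacetime region, the support condition and the loss of derivatives. On the regions considered there the two solutions agree, so the higher-order estimates of \cite{DO} apply to $u$ under the hypotheses of that paper.
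\end{remark}

\begin{remark}
The regularity is optimal. Cut off $u^*[-\lambda]-u^*[-1]$ smoothly to $r\le4\lambda$, without changing it on $r\le2\lambda$. For $b<0$, this perturbation has norm $O(\lambda^{|b|})$ in $\HH^b$, and it produces blowup at time $\lambda$.
\end{remark}

\begin{remark}
All statements, including the uniqueness statements, concern the symmetry class above. We do not determine the sharp regularity across the Cauchy horizon, and we do not prove Theorem \ref{T3} for rough data.
\end{remark}

\subsection{Related results}
I.~Kadar and L.~Kehrberger \cite{KK} reach the Cauchy horizon near the singularity for corotational wave maps and a large class of blowup solutions. They assume a certain regularity along the backward light cone, which for our solution they deduce from \cite{BDS} when $n=3$. They also extend the solution weakly and non-uniquely across a part of the horizon away from the singular point.

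The stability of $u^*$ for wave maps with data given \emph{after} the singularity was proved by A.~Bonk and R.~Donninger \cite{BD} inside light cones for odd $n$, and by A.~Sanwal, B.~Sch\"orkhuber and D.~Wallauch \cite{SSW} at the critical regularity for $n=4$. Proposition \ref{P:fix} with $t_0=1$ gives forward stability at the critical regularity for both models in all dimensions. In a different direction, which our results do not cover, R.~Donninger and F.~Moscatelli \cite{DM} proved stability of the wave maps blowup without symmetry.

That self-similar profiles can cause non-uniqueness is known from \cite{ST,CST,Ger}. For weak-strong uniqueness via the energy inequality we refer to \cite{Str,Wid}, whose approach we follow at regular times. The corresponding continuation problem for the harmonic map heat flow is studied in \cite{BB11,GGM}.

\subsection{Notation}
We put $\sigma=s-\frac12\ge1$, $\rho=\sqrt{t^2+r^2}$ and $\Lambda=t\pd_t+r\pd_r$. By $\sH^k$ we denote the space of functions $f(r)$ with $f\circ\exp\in H^k(\RR)$. A function whose $r\pd_r$-derivatives of orders $0,\dots,\lceil k\rceil$ are bounded by $M$ multiplies $\sH^k$ with norm $\lesssim M$. Elements of $\sH^s$ multiply $\sH^k$ for $0\le k\le s$. They are continuous and vanish at $0$ and $\infty$.

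For $r>0$, \eqref{eq} is a semilinear wave equation in one space dimension and solutions are locally bounded. We freely use the standard consequences: in domains of dependence that avoid the axis $r=0$, solutions are unique, inherit smoothness from the data and satisfy the usual multiplier identities.

\section{The stability problem in corotational symmetry}
\subsection{Formulation and function spaces}
We place the singularity at the origin and write $u=u^*+w$. Then \eqref{eq} becomes
\begin{equation}\label{pert}
w_{tt}+Lw=r^{-2}\big(Ww+N(w)\big),\qquad L=-\pd_r^2-\frac{m-1}r\pd_r+\frac{g'(0)}{r^2},
\end{equation}
where
\[
W=g'(0)-g'(u^*),\qquad N(w)=-\sum_{j\ge2}\frac{g^{(j)}(u^*)}{j!}w^j .
\]
Since $g'(0)=\ell(\ell+m-2)$, the substitution $\phi=r^{-\ell}w$ turns $L$ into $-\Delta$ on radial functions in $\RR^d$. Explicitly, $W=2(m-1)\sin^2u^*$ or $W=3mu^*(2-u^*)$. Hence $r^{-2}W$ is smooth on $\RR^{1,d}\setminus\{0\}$ and
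\begin{equation}\label{W}
|(r\pd_r)^jW|\lesssim_j r^2\rho^{-2}.
\end{equation}
The \emph{symmetry mode} $\zeta=\pd_tu^*$ solves the linearized equation. It is homogeneous of degree $-1$ and has no zeros for $t\ne0$, $r>0$.

By Lemma \ref{L:mellin},
\begin{equation}\label{norm}
\|\ff\|_{\HH^b}\simeq\|r^{-b}f_1\|_{\sH^{s+b}}+\|r^{1-b}f_2\|_{\sH^{s+b-1}},\qquad |b|\le\tfrac12 .
\end{equation}
The explicit formulas show that $t\mapsto u^*[t]-u^*[-1]$ is a smooth curve in each $\HH^b$ for $t<0$. For functions on $\RR\times(0,\infty)$ we define
\begin{gather*}
\|w\|_{Y^b}=\|r^{-\frac12-b}w\|_{L^2_t\sH^{\sigma+b}},\qquad
\|w\|_{X^b}=\|w\|_{Y^b}+\|r^{-b}w\|_{L_t^\infty\sH^{s+b}},\\
\|w\|_{Z^b_k}=\|r^{\frac12}\rho^{-1-b}w\|_{L_t^2\sH^k}.
\end{gather*}
The indices $b=0$ and $k=\sigma$ are omitted. The norms of $X,Y,Z$ are scaling invariant. By \eqref{W},
\begin{equation}\label{YZ}
\|w\|_{Z^b_{\sigma+b}}\lesssim\|w\|_{Y^b},\qquad\|Ww\|_{Y^b}\lesssim\|w\|_{Z^b_{\sigma+b}},\qquad0\le b\le\tfrac18 .
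\end{equation}
Let $\mathbf S_0(t)$ be the propagator of $\pd_t^2+L$, which is unitary on each $\HH^b$, and let
\[
(\GG h)[t]=\int_{-\infty}^t\mathbf S_0(t-t')\big(0,r^{-2}h(t')\big)\dd t' .
\]
The following form of the Kato smoothing estimate is proved in Appendix \ref{AppB}.

\begin{proposition}\label{P:free}
Let $0\le b\le\frac18$. Then
\[
\|[\mathbf S_0(\cdot)\ff]_1\|_{X^b}\lesssim\|\ff\|_{\HH^b},\qquad
\|\GG h\|_{X^b}+\sup_t\|(\GG h)[t]\|_{\HH^b}\lesssim\|h\|_{Y^b}.
\]
The map $t\mapsto\mathbf S_0(-t)(\GG h)[t]\in\HH^b$ is continuous and has a limit as $t\to\infty$.
\end{proposition}

\subsection{Outline of the paper}
We treat the past and the future of the singularity together, by inverting $I-K$ with $Kw=\GG(Ww)$ on the whole time axis. The operator $K$ commutes with dilations and is compact between dyadic time intervals. Floquet theory for the dilation by $2$ then reduces the inversion to a Liouville theorem, so no high-frequency resolvent analysis is needed. In the past, the Liouville theorem follows from the linear theory of \cite{DO}. In the future, it follows because $\zeta$ has no zeros, a fact that is also exploited in \cite{BD}. This is done in Section \ref{S3}.

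In Section \ref{S4} we close the nonlinear estimates with the algebra property of $\sH^s$. As in \cite{D11,DO}, one correction term remains, and it is removed in Section \ref{S5} by the choice of $T$. Theorem \ref{T3} rests on a relative energy on the hyperboloids inside the future light cone, for which Appendix \ref{AppA} provides the tools.

\section{Existence and stability of the linearized flow}\label{S3}
\subsection{The potential on dyadic time intervals}
Let $J_j=\{2^j\le|t|<2^{j+1}\}$ for $j\in\mathbb Z$.

\begin{lemma}\label{L:blocks}
Let $|b|\le\frac18$, $|c|\le\frac12$ and $|b-c|\le\frac12$. If $w$ is supported in $J_j$, then
\begin{align}
\sup_t\|(Kw)[t]\|_{\HH^c}&\lesssim2^{(b-c)j}\|w\|_{Z^b},\label{b1}\\
\|1_{J_i}Kw\|_{Z^b_{\sigma+1/4}}&\lesssim2^{-|i-j|/8}\|w\|_{Z^b}.\label{b2}
\end{align}
Thus $K:Z^b\to Z^b_{\sigma+1/4}$ is bounded. Each $1_{J_i}K1_{J_j}$ is compact on $Z$.
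\end{lemma}
\begin{proof}
We have $r^{\frac12-c}\rho^{b-1}\le|t|^{b-c-\frac12}$ and $r^{\frac12+c}\rho^{-1-b}\le|t|^{c-b-\frac12}$, with the same bounds up to constants for $r\pd_r$-derivatives. Since $s+c-1\le\sigma$, this and \eqref{W} give
\begin{align*}
\|r^{-1-c}Ww\|_{\sH^{s+c-1}}&\lesssim|t|^{b-c-\frac12}\|r^{\frac12}\rho^{-1-b}w\|_{\sH^\sigma},\\
\|r^{\frac12}\rho^{-1-b}v\|_{\sH^{s+c}}&\lesssim|t|^{c-b-\frac12}\|r^{-c}v\|_{\sH^{s+c}} .
\end{align*}
The first line, \eqref{norm} and Cauchy-Schwarz in $t$ yield \eqref{b1}. The second line with $v=Kw$ yields the factor $2^{(b-c)(j-i)}$. Taking $c=\frac14$ for $j\ge i$ and $c=-\frac14$ for $j<i$ proves \eqref{b2}.

For compactness take $b=c=0$. Then $Kw$ is bounded in $L^\infty\sH^s$ and $r\pd_tKw$ is bounded in $L^\infty\sH^{s-1}$. On $J_i$, the weight $r^{1/2}\rho^{-1}$ tends to zero uniformly as $r\to0$ and $r\to\infty$. As $\sigma<s$, the theorems of Rellich and Arzel\`a-Ascoli apply.
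\end{proof}

If only $\sup_j\|1_{J_j}w\|_Z<\infty$, we define $Kw=\sum_jK(1_{J_j}w)$. By \eqref{b1}, the sum over $j\le0$ converges in $C_b(\RR;\HH^{-1/2})$ and the sum over $j>0$ converges in $C_b(\RR;\HH^{1/2})$.

\subsection{A Liouville theorem}
Our only input on the mode stability of $u^*$ is the following result. It is the case of the height function $h\equiv-1$ in \cite[Propositions 3.5 and 3.6]{DO}, which rely on \cite{CDG,GloYM}.

\begin{theorem}[Donninger-Ostermann]\label{T:DO}
Let $k>s$ be an integer and $R\ge1$. For $t<0$, write the equation $\phi_{tt}-\Delta\phi=r^{-2}W\phi$ in $\{|x|<R|t|\}\subset\RR^{1,d}$ in the variables $-\log|t|$, $\xi=x/|t|$ and $\Phi=(|t|^\ell\phi,|t|^{\ell+1}\phi_t)$. It is governed by a strongly continuous semigroup $\mathbf S$ on the radial subspace of $H^k(\mathbb B^d_R)\times H^{k-1}(\mathbb B^d_R)$. There are an $\omega>0$ and a bounded projection $\mathbf P$ onto the line given by $\phi=r^{-\ell}\zeta$, which commutes with $\mathbf S$, such that $\|\mathbf S(\tau)(I-\mathbf P)\|\lesssim\ee^{-\omega\tau}$.
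\end{theorem}

The region $\{|x|<R|t|\}$ is a domain of determinacy. By density of smooth data, every solution with $\phi[\,\cdot\,]\in C(H^k_\loc\times H^{k-1}_\loc)$ therefore restricts to an orbit of $\mathbf S$.

\begin{proposition}\label{P:Liou}
Let $t_0\neq0$. Suppose that $\sup_j\|1_{J_j}1_{t<t_0}w\|_Z<\infty$ and $w=Kw$ for $t<t_0$. If $t_0<0$, then $w$ is a constant multiple of $\zeta$ for $t<t_0$. If $t_0>0$, then $w=0$ for $t<t_0$.
\end{proposition}
\begin{proof}
\emph{Case $t_0<0$.} Summing \eqref{b1} with $c=\frac12$ gives $\|w[t]\|_{\HH^{1/2}}\lesssim|t|^{-1/2}$. Let $\phi=r^{-\ell}w$. By Lemma \ref{L:mellin} and \eqref{W},
\[
\|r^{-2}W\phi\|_{\dot H^s}\simeq\|r^{-2}Ww\|_{\sH^s}\lesssim|t|^{-\frac32}\|r^{-\frac12}w\|_{\sH^s}\lesssim|t|^{-2}.
\]
So the Duhamel integral also converges in $\dot H^{s+1}\times\dot H^s$, with norm $\lesssim|t|^{-1}$. After rescaling, $\Phi$ is bounded in $\dot H^{s+c}\times\dot H^{s+c-1}$ for $c=\frac12$ and $c=1$, uniformly in $t<t_0$. Since $s+\frac12<\frac d2$, it is bounded in $H^k(\mathbb B^d_R)\times H^{k-1}(\mathbb B_R^d)$ for $k=\lfloor s\rfloor+1$ and each $R$. We apply Theorem \ref{T:DO} with an initial time tending to $-\infty$ and obtain $(I-\mathbf P)\Phi=0$. As $R$ is arbitrary, $w$ is a multiple of $\zeta$.

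\emph{Case $t_0>0$.} We may assume that $w$ is real. By the first case, $w=\gamma\zeta$ for $t<0$. Since $\|1_{J_j}1_{t<0}\zeta\|_Z\simeq2^{-j}$, we have $\gamma=0$. Now \eqref{b1} with $c=-\frac12$ gives $\|w[t]\|_{\HH^{-1/2}}\lesssim t^{1/2}$ for $0<t<t_0$. Hence $w=0$ for $r\ge t$, and by \eqref{norm}
\[
\int_0^t(w_t^2+w_r^2)r^{m-1}\dd r\lesssim t^{m-3}\|w[t]\|^2_{\HH^{-1/2}}\lesssim t^{m-2}.
\]
For $t>0$, the function $r^{-\ell}w$ is a finite energy solution of a linear wave equation in $\RR^d$ with smooth potential. We extend it as such to all $t>0$. Then Lemma \ref{L:decay} applies. In the coordinates of Appendix \ref{AppA}, put
\[
E=\frac12\int w_\tau^2\dd\mu+\frac12\mathfrak q_0(w),\qquad E_1=\int\Big(ww_\tau+\frac{m-1}2w^2\Big)\dd\mu .
\]
Multiplying the linearization of \eqref{hyp} by $w_\tau$ and by $w$ gives, for $\tau<\tau_0$,
\[
E'=-(m-1)\int w_\tau^2\dd\mu,\qquad E_1'=\int w_\tau^2\dd\mu-\mathfrak q_0(w).
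\]
There are no boundary terms at $y=\infty$ by Lemma \ref{L:decay}, and none at $y=0$ by approximation with smooth solutions. For small $\eps>0$, Lemma \ref{L:coer} and \eqref{Hardy} show that $E+\eps E_1\simeq E\ge0$ and that $\ee^{c\tau}(E+\eps E_1)$ is nonincreasing for some $c>0$. By Lemma \ref{L:decay}, $\int_{\tau-1}^\tau E$ stays bounded as $\tau\to-\infty$. Thus $E=0$ for $\tau<\tau_0$. So $w$ vanishes for small $t>0$, and hence for all $t>0$.
\end{proof}

\subsection{Global inversion}
\begin{proposition}\label{P:inv}
The operator $I-K$ has a bounded inverse $\mathcal R$ on $X$. There is an $a\in(0,\frac18]$ such that $\|\mathcal Rh\|_{X^a}\lesssim\|h\|_{X^a}$ for all $h\in X\cap X^a$.
\end{proposition}
\begin{proof}
We first invert on the complexification of $Z$. The dilation $Dw=w(2\,\cdot,2\,\cdot)$ is unitary on $Z$ and commutes with $K$. The map $w\mapsto(1_{J_0}D^jw)_j$ identifies $Z$ with $\ell^2(\mathbb Z;1_{J_0}Z)$. It turns $K$ into convolution with the operators $K_j=1_{J_0}D^jK1_{J_0}$. By Lemma \ref{L:blocks}, the symbol $\widehat K(z)=\sum_jz^{-j}K_j$ is compact and norm continuous on $|z|=1$.

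If $\widehat K(z)w_0=w_0$, then the sequence $(z^jw_0)_j$ defines a function with $\sup_j\|1_{J_j}w\|_Z<\infty$ and $w=Kw$. It vanishes by Proposition \ref{P:Liou}. So $I-\widehat K(z)$ is invertible by the Fredholm alternative, and the inverse is bounded on the circle by continuity. By Plancherel's theorem, $I-K$ has a bounded inverse $\mathcal R$ on $Z$.

Next, the operators $\rho^{-b}K\rho^b$ are uniformly bounded on $Z$ for complex $|b|\le\frac18$, by Lemma \ref{L:blocks}. They are weakly analytic on test functions, hence analytic. So $I-\rho^{-b}K\rho^b$ is invertible on some disc $|b|\le a$. For a test function $h$, the identity
\[
(I-\rho^{-b}K\rho^b)^{-1}\rho^{-b}h=\rho^{-b}\mathcal Rh
\]
holds for imaginary $b$, since $\rho^b$ is then an automorphism of $Z$. Both sides are analytic with values in distributions, so it holds for $b=a$. By density, $\|\mathcal Rh\|_{Z^a}\lesssim\|h\|_{Z^a}$ on $Z\cap Z^a$.

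Finally, let $b\in\{0,a\}$, $h\in X\cap X^b$ and $w=\mathcal Rh=h+Kw$. By Lemma \ref{L:blocks} and \eqref{YZ},
\[
\|Ww\|_{Y^b}\lesssim\|w\|_{Z^b_{\sigma+b}}\lesssim\|h\|_{Y^b}+\|w\|_{Z^b}\lesssim\|h\|_{Y^b}.
\]
Proposition \ref{P:free} now bounds $Kw$ in $X^b$.
\end{proof}

From now on, $a$ is fixed as in Proposition \ref{P:inv}.

\section{Nonlinear stability analysis}\label{S4}
\subsection{Estimates for the nonlinearity}
The functions $g^{(j)}(u^*)$ multiply $\sH^{\sigma+b}$ with norm $\lesssim2^j$, uniformly in $t$. For $b\in\{0,a\}$ we have $\sigma+b\le s$, and therefore
\[
\|g^{(j)}(u^*)w_1\cdots w_j\|_{Y^b}\le C^j\|w_1\|_{Y^b}\prod_{i\ge2}\|w_i\|_{L^\infty\sH^s}.
\]
So $N$ is an everywhere convergent power series from $X$ to $Y$ and from $X\cap X^a$ to $Y\cap Y^a$. For $\|w\|_X\le1$ and $b\in\{0,a\}$,
\begin{equation}\label{N}
\|N(w)\|_{Y^b}\lesssim\|w\|_X\|w\|_{X^b},\qquad\|N'(w)v\|_{Y^b}\lesssim\|w\|_X\|v\|_{X^b}.
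\end{equation}

\subsection{Stabilized evolution}
For $t_0\in\{-1,1\}$, let $\mathcal U\ff=1_{t\ge t_0}[\mathbf S_0(t-t_0)\ff]_1$. We consider on the whole time axis the equation
\begin{equation}\label{fix}
w=\mathcal U\ff+Kw+\GG\big(1_{t\ge t_0}N(w)\big).
\end{equation}

\begin{proposition}\label{P:fix}
There are $\delta_0,\eps_0>0$ such that for $\|\ff\|_\HH<\delta_0$, equation \eqref{fix} has a unique solution $w_\ff$ with $\|w_\ff\|_X\le\eps_0$. It has the following properties.
\begin{enumerate}
\item On $[t_0,\infty)$ it solves \eqref{pert} and $w_\ff[\,\cdot\,]$ is continuous in $\HH$. The limit of $\mathbf S_0(-t)w_\ff[t]$ as $t\to\infty$ exists in $\HH$. Moreover, $w_{\mathbf 0}=0$ and
\[
\|w_\ff-w_{\mathbf g}\|_X+\sup_{t\ge t_0}\|w_\ff[t]-w_{\mathbf g}[t]\|_\HH\lesssim\|\ff-\mathbf g\|_\HH .
\]
\item If $t_0=1$, then $w_\ff[1]=\ff$. If $t_0=-1$, then $w_\ff=\Gamma(\ff)\zeta$ for $t<-1$ and $w_\ff[-1]=\ff+\Gamma(\ff)\zeta[-1]$. Here $\Gamma$ is continuous and $\Gamma(\ff)=\Gamma_0(\ff)+O(\|\ff\|_\HH^2)$, where $\Gamma_0$ is a bounded linear functional with $\Gamma_0(\zeta[-1])=-1$.
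\item If also $\ff\in\HH^a$, then $w_\ff[\,\cdot\,]\in C([t_0,\infty);\HH^a)$, with norm $\lesssim\|\ff\|_{\HH^a}$. The map $\ff\mapsto w_\ff$ is smooth from $\{\ff\in\HH\cap\HH^a:\|\ff\|_\HH<\delta_0\}$ to $X\cap X^a$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write \eqref{fix} as $w=\mathcal R\big(\mathcal U\ff+\GG(1_{t\ge t_0}N(w))\big)$. By Propositions \ref{P:free} and \ref{P:inv} and by \eqref{N}, the right-hand side is a contraction on a small ball of $X$. Since $Ww+N(w)\in Y$, Proposition \ref{P:free} gives (1).

For $t<t_0$ we have $w=Kw$, so Proposition \ref{P:Liou} applies. As $(Kw)[t]$ is continuous at $t_0$, this gives the formulas for $w_\ff[t_0]$. Define $\Gamma_0$ by $\mathcal R\,\mathcal U\ff=\Gamma_0(\ff)\zeta$ for $t<-1$. The expansion of $\Gamma$ follows from $\|w_\ff-\mathcal R\,\mathcal U\ff\|_X\lesssim\|\ff\|_\HH^2$. Since $\|\zeta[t]\|_\HH\to0$ as $t\to-\infty$, Duhamel's formula gives
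\[
K(1_{t<-1}\zeta)=1_{t<-1}\zeta+\mathcal U\zeta[-1].
\]
So $\mathcal R\,\mathcal U\zeta[-1]=-1_{t<-1}\zeta$, which completes (2).

For (3), the Picard iterates satisfy $\|w_{j+1}\|_{X^a}\le C\|\ff\|_{\HH^a}+C\eps_0\|w_j\|_{X^a}$. For small $\eps_0$ this gives $\|w_\ff\|_{X^a}\lesssim\|\ff\|_{\HH^a}$, and Proposition \ref{P:free} gives the claim in $\HH^a$. By \eqref{N}, the derivative in $w$ of the right-hand side has norm less than $1$ on $X\cap X^a$. Smoothness follows from the implicit function theorem.
\end{proof}

\subsection{Uniqueness at regular times}
\begin{lemma}\label{L:uniq}
Let $0\notin[t_1,t_2]$. Two solutions $w,\widetilde w$ of \eqref{pert} with $w[\,\cdot\,],\widetilde w[\,\cdot\,]\in C([t_1,t_2];\HH)$ and $w[t_1]=\widetilde w[t_1]$ coincide.
\end{lemma}
\begin{proof}
It suffices to prove this on $[t_1,t_1+\eps]$ for small $\eps$. The difference $v=\widetilde w-w$ is bounded and supported in $r\le t-t_1$. It solves $v_{tt}+Lv=r^{-2}\vartheta v$ with
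\[
\vartheta=g'(0)-\int_0^1g'(u^*+w+\theta v)\dd\theta .
\]
The supremum of $|\vartheta|$ over $r\le\eps$, $t_1\le t\le t_1+\eps$ tends to zero with $\eps$. Since $d>\ell+2$, a cutoff argument shows that $\phi=r^{-\ell}v$, extended by zero for $t<t_1$, solves $\phi_{tt}-\Delta\phi=r^{-2}\vartheta\phi$ across the axis. Also $r^{-1}\phi\in L^2$, because $m\ge3$. Now \eqref{ret} gives $\|r^{-1}\phi\|_{L^2}\le\frac12\|r^{-1}\phi\|_{L^2}$ on $[t_1,t_1+\eps]\times\RR^d$.
\end{proof}

\section{Proof of the main results}\label{S5}
\subsection{Proof of Theorem \ref{T1}}
For $T$ near $1$, put $\theta=1-1/T$ and
\[
\ff^T=\big(f_1(T\,\cdot),Tf_2(T\,\cdot)\big)+u^*[-1+\theta]-u^*[-1].
\]
This is continuous in $(\ff,T)$ with values in $\HH$, and $\ff^T=\theta\zeta[-1]+O(\|\ff\|_\HH+\theta^2)$. Proposition \ref{P:fix} with $t_0=-1$ gives
\[
\Gamma(\ff^T)=-\theta+O(\|\ff\|_\HH+\theta^2).
\]
By the intermediate value theorem, $\Gamma(\ff^T)=0$ for some $T$ with $|T-1|\lesssim\|\ff\|_\HH$. With $w=w_{\ff^T}$, the function
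\begin{equation}\label{resc}
u(t,r)=(u^*+w)\Big(\frac{t-T}T,\frac rT\Big)
\end{equation}
is a solution with the required data and satisfies the bound in (1). Item (2) follows from $w\in C([-1,\infty);\sH^s)$. Scattering is part of Proposition \ref{P:fix}. Free waves with data in $C_c^\infty(\RR^d)$ satisfy $|r^\ell\phi|\lesssim t^{-(m-1)/2}$, so the rest of (3) follows by density.

Let $(\widetilde T,\widetilde u)$ be another pair as in the theorem. By Lemma \ref{L:uniq}, $\widetilde u=u$ for $t<\min\{T,\widetilde T\}$, hence also at $t=\min\{T,\widetilde T\}$. We have $u(t,0+)=0$ for $t<T$, whereas $u(T,0+)$ equals $\pi$ or $1/\beta$. The same holds for $(\widetilde T,\widetilde u)$. Hence $\widetilde T=T$.

Define $\widetilde w$ from $\widetilde u$ as in \eqref{resc}. Then $\widetilde w[0]=w[0]$, so $w[t_1]$ and $\widetilde w[t_1]$ are small in $\HH$ for small $t_1>0$. We apply Proposition \ref{P:fix} with $t_0=1$, rescaled to the initial time $t_1$. By Lemma \ref{L:uniq}, the solutions it provides are $w$ and $\widetilde w$. Thus
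\[
\sup_{t\ge t_1}\|\widetilde w[t]-w[t]\|_\HH\lesssim\|\widetilde w[t_1]-w[t_1]\|_\HH
\]
with a constant independent of $t_1$. Letting $t_1\to0$ gives $\widetilde w=w$.

Finally, if $\ff_j\to\ff$, then every limit point $T'$ of the blowup times satisfies $\Gamma(\ff^{T'})=0$. So $T'=T$ by uniqueness, and continuous dependence follows from Proposition \ref{P:fix}. \qed

\medskip
From here on we use the rescaled variables of \eqref{resc}. Thus $u=u^*+w$, the data are given at $t=-1$, and the singularity is at the origin.

\subsection{Proof of Theorem \ref{T2}}
Item (1) follows from Proposition \ref{P:fix}, \eqref{norm} and the Sobolev embedding on the line, since $s+a-1>\frac12$.

Let $r^{-\ell}\ff\in C_c^\infty(\RR^d)^2$. The function $r^{-\ell}u$ solves a semilinear wave equation in $\RR^d$ with smooth nonlinearity. So there is a smooth solution near $t=-1$, which equals $u^*(t+\theta,r)$ for large $r$. By Lemma \ref{L:uniq} it is our solution. Hence
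\[
\mathbf g_\lambda=\big(w(-\lambda,\lambda\,\cdot),\lambda w_t(-\lambda,\lambda\,\cdot)\big)
\]
is a smooth curve in $\HH\cap\HH^a$ for $\lambda\le1$ near $1$. The function $1_{t\ge-1}w(\lambda t,\lambda r)$ is small in $X$ and solves \eqref{fix} with data $\mathbf g_\lambda$, so it equals $w_{\mathbf g_\lambda}$. Differentiating in $\lambda$ and using Proposition \ref{P:fix}(3), we find
\begin{equation}\label{conormal}
\Lambda^kw\in C_b([-1,\infty);\sH^s\cap r^a\sH^{s+a}),\qquad|\Lambda^kw|\lesssim_k\min\{1,r^a\}.
\end{equation}

We next prove smoothness in $\{|x|<|t|\}$. For $t\ne0$, the function $\phi=r^{-\ell}w$ solves $\phi_{tt}-\Delta\phi=\mathcal F(t,x,\phi)$ in $\RR^d$ with smooth $\mathcal F$. By \eqref{W}, \eqref{conormal} and, for wave maps, $|g''(u^*)|\lesssim r/|t|$, we have locally
\[
|\Lambda^k(t^2\mathcal F)|\lesssim\Big(1+\sum_{j\le k}|\Lambda^j\phi|\Big)^{1+2/\ell}.
\]
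Substituting $t\pd_t=\Lambda-x\cdot\nabla$ shows that $(t^2\Delta-x^ix^j\pd_i\pd_j)\Lambda^k\phi$ is a linear combination of $\Lambda^k(t^2\mathcal F)$ and of $\Lambda^j\phi$ and $x\cdot\nabla\Lambda^j\phi$ with $j\le k+2$. For fixed $t$, the operator on the left is elliptic in $|x|<|t|$.

By \eqref{conormal}, all $\Lambda^k\phi$ lie in $L^p_\loc$ for some $p>d/\ell$, locally uniformly in $t$. Interior elliptic regularity puts them in $W_\loc^{1,p}+W_\loc^{2,p/(1+2/\ell)}$. This lowers $1/p$ by $\min\{\frac1d,\frac2\ell(\frac\ell d-\frac1p)\}$. After finitely many steps all $\Lambda^k\phi$ are locally bounded, and further iteration gives smoothness.

In particular, $r^{-\ell}u$ is bounded on $[-1,t_1]\times\RR^d$ for every $t_1<0$. By the standard continuation criterion, it is smooth for all $t<0$. Smoothness propagates from there to $\{r>t\ge0\}$ without meeting the axis. \qed

\subsection{Proof of Theorem \ref{T3}}
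\emph{Step 1: the flux at the axis.} Let $\chi_\eps(r)=\chi(r/\eps)$, where $\chi$ is smooth, $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Energy is conserved off the axis. Testing with $\varphi\chi_\eps$ shows that a solution $\widetilde u$ with locally bounded energy is admissible if and only if
\begin{equation}\label{flux}
\lim_{\eps\to0}\iint\widetilde u_t\widetilde u_r\,\varphi\,\chi_\eps'\,r^{m-1}\dd r\dd t\ge0
\end{equation}
for all nonnegative test functions $\varphi$. The function $r(|u^*_t|+|u^*_r|)$ is bounded and tends to zero as $r\to0$ for $t\neq0$. Also $rw_t$ and $rw_r$ lie in $L^\infty\sH^0$. Since $m\ge3$, the limit \eqref{flux} vanishes for $u$ by dominated convergence, and
\begin{equation}\label{Morrey}
\int_0^Re(u)r^{m-1}\dd r\lesssim R^{m-2}\qquad\text{for all }t,R .
\end{equation}
So $u$ is admissible.

Let $\widetilde u$ be admissible with the same data and put $v=\widetilde u-u$. For $t\ne0$, the derivatives of $u$ are locally bounded up to the axis. Moreover,
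\[
\eps^{-1}\int_\eps^{2\eps}(1+|\widetilde u_t|+|\widetilde u_r|)r^{m-1}\dd r\lesssim\eps^{m/2-1}.
\]
Hence \eqref{flux} also holds with $v$ in place of $\widetilde u$, if $\varphi$ is supported in $\{t\ne0\}$.

Let $Q(u,v)=G(u+v)-G(u)-g(u)v$ and $\iota=\ell-1\in\{0,1\}$. For bounded $u$ and all real $v$,
\begin{equation}\label{Q1}
|Q|+|\pd_uQ|\lesssim v^2+\iota v^4,\qquad\iota v^4\lesssim Q+Cv^2,\qquad\iota v^4\lesssim v\,\pd_vQ+C|v| .
\end{equation}
If $G(u_0)=0$, then $Q(u_0,v)=G(u_0+v)\ge0$ and $\iota v^4\lesssim G(u_0+v)+v^2$. Therefore
\begin{equation}\label{Q2}
Q(u,v)\ge-C|u-u_0|v^2\qquad\text{for $u$ near }u_0 .
\end{equation}

\emph{Step 2: regular times.} Suppose that $\widetilde u[t]=u[t]$ for $t\le t_1$, where $t_1\ne0$. Then $v$ is supported in $r\le t-t_1$. For $r>0$,
\[
\pd_t\Big(\frac{v_t^2+v_r^2}2+\frac Q{r^2}\Big)-r^{1-m}\pd_r(r^{m-1}v_tv_r)=\frac{u_t\,\pd_uQ}{r^2}.
\]
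Let $E(t)$ be the integral of the first bracket against $r^{m-1}\dd r$. For $t$ near $t_1$, \eqref{Q1}, \eqref{Q2} and Hardy's inequality give
\[
E\simeq\int\Big(v_t^2+v_r^2+\frac{v^2+\iota v^4}{r^2}\Big)r^{m-1}\dd r .
\]
By \eqref{flux} for $v$, we have $E(t)\lesssim\int_{t_1}^tE$ for almost all such $t$. So $v=0$ slightly beyond $t_1$. It follows that $v=0$ for $t\le0$ and for $r\ge t$. It also follows that $v\equiv0$ once we know that $v=0$ for small $t>0$.

\emph{Step 3: the relative energy on hyperboloids.} The local energy inequality in backward cones with base at time $-\min\{t,1\}$, together with \eqref{Morrey}, gives
\begin{equation}\label{typeI}
\int_0^te(\widetilde u)r^{m-1}\dd r\lesssim t^{m-2}\qquad\text{for all }t>0 .
\end{equation}
In particular, $v$ is bounded on $r\ge t/2$ and Lemma \ref{L:decay} applies. In the coordinates of Appendix \ref{AppA}, put
\[
E(\tau)=\int\Big(\frac{v_\tau^2+v_y^2}2+\frac Q{\sinh^2y}\Big)\dd\mu,\qquad
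B(\tau)=\int\Big(v_\tau^2+v_y^2+\frac{\iota v^4}{\sinh^2y}\Big)\dd\mu .
\]
Then $|E|\lesssim B$ and $\int_{\tau-1}^\tau B\lesssim1$ for $\tau\le\tau_0$. We subtract the equations \eqref{hyp} for $\widetilde u$ and $u$ and multiply by $v_\tau\varphi(\tau)\chi_\eps(r)$ with $\varphi\ge0$. There is no contribution from $y=\infty$ by Lemma \ref{L:decay}. We have
\[
v_\tau v_y=t^2v_tv_r+O(r)(v_t^2+v_r^2),\qquad \pd_y\chi_\eps=t\chi_\eps',\qquad \pd_\tau\chi_\eps=r\chi_\eps' .
\]
Terms containing the bounded factor $r\chi_\eps'$ vanish as $\eps\to0$, and the remaining term at the axis has a sign by \eqref{flux}. Thus, in the sense of distributions,
\begin{equation}\label{Eineq}
E'+(m-1)\int v_\tau^2\dd\mu\le\int\frac{u_\tau\,\pd_uQ}{\sinh^2y}\dd\mu\lesssim\ee^{a\tau}B .
\end{equation}
In the last step we used $|u_\tau|=|\Lambda w|\lesssim\ee^{a\tau}\sinh^ay$, \eqref{Q1}, \eqref{Hardy} and the boundedness of $v$ for $y\ge1$. It follows that
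\begin{equation}\label{diss}
\int_{-\infty}^{\tau_0}\int v_\tau^2\dd\mu\dd\tau<\infty .
\end{equation}

\emph{Step 4: the limit at the singularity.} Let $\tau_j\to-\infty$. By \eqref{Morrey} and \eqref{typeI}, the translates $v(\tau+\tau_j,y)$ are bounded in $C^{1/2}_\loc(\RR\times(0,\infty))$. So a subsequence converges locally uniformly. By \eqref{diss}, the limit $v^\infty$ depends only on $y$. By \eqref{conormal}, $u^*+v^\infty$ is a stationary solution of \eqref{hyp}. It has finite energy near $y=0$, and $v^\infty=O(\ee^{-(m-1)y})$ at infinity. If $m\ge4$, then $v^\infty=0$ by Lemma \ref{L:rigid}.

Let $m=3$ and suppose that $\widetilde u$ is differentiable at the point of the horizon with null coordinates $(p,q)=(0,q_0)$. Then so is $V=rv$, which vanishes for $p\le0$. Hence $V(p,q_0)=o(p)$. For large $y$, integrating the bound on $V_q$ in \eqref{Vb} gives $|V(p,\ee^{2y}p)|\le o(p)+Cp\,\ee^{-2y}$. Therefore $v^\infty=O(\ee^{-4y})$. The function $\psi=v^\infty\sinh y$ solves $\psi''=(1+O(\ee^{-2y}))\psi$ and is $O(\ee^{-3y})$. So $v^\infty=0$ in this case as well.

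As the sequence was arbitrary, in both cases
\begin{equation}\label{unif}
\sup_{y\ge\eps}|v(\tau,y)|\to0\qquad\text{as }\tau\to-\infty,\text{ for each }\eps>0 .
\end{equation}

\emph{Step 5: conclusion.} We test the equation for $v$ with $\varphi v$, where $\varphi=\varphi_0(\tau-\tau_j)$ for a fixed bump function $\varphi_0\ge0$. The axis does not contribute, by Hardy's inequality. This gives
\[
\iint\varphi\Big(v_y^2+\frac{v\,\pd_vQ}{\sinh^2y}\Big)\dd\mu\dd\tau=\iint\big(\varphi v_\tau^2+\varphi'vv_\tau-(m-1)\varphi vv_\tau\big)\dd\mu\dd\tau .
\]
The right-hand side tends to zero by \eqref{diss}. Also $\iint\varphi|v|\sinh^{-2}y\dd\mu\dd\tau\to0$. Indeed, we use Cauchy-Schwarz and \eqref{Hardy} for small $y$, \eqref{vb} for large $y$, and \eqref{unif} in between. So \eqref{Q1} gives $\int\varphi B\dd\tau\to0$.

Next, we bound $Q$ from below by \eqref{Q2} for $y\le\eps$ and by Taylor's theorem for $y>\eps$. With \eqref{conormal} and \eqref{Hardy}, we obtain for very negative $\tau$
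\[
2E\ge\int v_\tau^2\dd\mu+\mathfrak q_\eps(v)-C\Big(\eps+\ee^{a\tau}+\sup_{y\ge\eps}|v|\Big)\int v_y^2\dd\mu .
\]
Fix $\eps$ small. Then Lemma \ref{L:coer}, \eqref{unif} and \eqref{Q1} show that $E\simeq B$ for all $\tau$ below some $\tau_*$. By \eqref{Eineq}, $E'\lesssim\ee^{a\tau}E$ there, and the means of $E$ tend to zero at $-\infty$. Gr\"onwall's inequality gives $E=0$ for $\tau<\tau_*$. So $v=0$ for $t<\ee^{\tau_*}$, and $v\equiv0$ by Step 2.

\emph{Step 6: a second solution for $m=3$.} In this dimension, $u^*$ takes on the horizon the value $u_e=3\pi/2$, respectively $u_e=1$, and $g$ is odd about $u_e$. Put
\[
\widehat u^*=u^*\quad\text{for }t\le r,\qquad\widehat u^*=2u_e-u^*\quad\text{for }t>r .
\]
This is a solution. Indeed, in null coordinates the equation reads $4\pd_p\pd_q(r(u-u_e))=-g(u)/r$, and $\pd_q(r(u^*-u_e))$ vanishes at $p=0$.

Since $g'(\widehat u^*)=g'(u^*)$, linearization around $\widehat u^*$ gives the same potential $W$. The function $r\pd_r\widehat u^*$ is bounded and $\sigma=1$, so \eqref{N} with $b=0$ remains valid for the new nonlinearity. As $\widehat u^*=u^*$ for $t\le0$, the existence part of the proof of Theorem \ref{T1} applies without change. It yields a solution $\widehat u$ with the given data, which is admissible by the argument of Step 1. For large $t$, we have $\widehat u(t,0+)=\pi$ instead of $2\pi$ for wave maps, and $\widehat u(t,0+)=2$ instead of $0$ for Yang-Mills. So $\widehat u\ne u$. \qed

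\appendix
\section{Hyperbolic coordinates}\label{AppA}
Inside the future light cone we use the coordinates
\[
t=\ee^\tau\cosh y,\qquad r=\ee^\tau\sinh y,\qquad p=t-r=\ee^{\tau-y},\qquad q=t+r=\ee^{\tau+y},
\]
and the measure $\mathrm d\mu=\sinh^{m-1}y\dd y$ on $(0,\infty)$. Then $\pd_\tau=\Lambda$, the function $u^*$ depends only on $y$, and \eqref{eq} becomes
\begin{equation}\label{hyp}
u_{\tau\tau}+(m-1)u_\tau-u_{yy}-(m-1)\coth y\;u_y+\frac{g(u)}{\sinh^2y}=0 .
\end{equation}
Test functions on $(0,\infty)$ are dense in $H^1(\mathrm d\mu)$. Integrating by parts against $(\cosh y\sinh^{m-2}y)'$ gives on this space
\begin{equation}\label{Hardy}
\int\Big(1+\frac1{\sinh^2y}\Big)v^2\dd\mu\lesssim\int v_y^2\dd\mu .
\end{equation}

\subsection{Decay towards the horizon}
\begin{lemma}\label{L:decay}
Let $v\in C((0,\infty);H^1_\loc)\cap C^1((0,\infty);L^2_\loc)$ vanish for $r\ge t$ and solve
\[
v_{tt}-v_{rr}-\frac{m-1}rv_r+\frac{\vartheta}{r^2}v=0\qquad(r>0),
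\]
where $\vartheta$ is bounded on $\{r\ge t/2\}$. Assume that $\int_0^t(v_t^2+v_r^2)r^{m-1}\dd r\lesssim t^{m-2}$ for small $t>0$. Then there are $M,\tau_0$ such that $V=r^{(m-1)/2}v$ satisfies
\begin{equation}\label{Vb}
|V|\lesssim p^{\frac{m-1}2},\qquad|V_q|\lesssim p^{\frac{m+1}2}q^{-2}\qquad\text{for }0<p\le\ee^{\tau_0},\ q\ge Mp .
\end{equation}
For $\tau\le\tau_0$, $y\ge1$ and $y_0\ge0$,
\begin{equation}\label{vb}
|v(\tau,y)|\lesssim\ee^{-(m-1)y},\qquad\int_{\tau-1}^\tau\int_{y_0}^\infty(v_\tau^2+v_y^2)\dd\mu\dd\tau'\lesssim\ee^{-(m-1)y_0}.
\end{equation}
\end{lemma}
\begin{proof}
On $\{r\ge t/2\}=\{q\ge3p\}$ the equation gives $|V_{pq}|\le C_0q^{-2}|V|$. Let $M=\max\{3,2C_0\}$. By the energy bound and $v(t,t)=0$, the function $v$ is bounded on $r\ge t/2$ for small $t$. In particular, $|V(p,Mp)|\lesssim p^{(m-1)/2}$ for small $p$.

Let $S$ be the supremum of $|V|$ over $0<p\le P$, $Mp\le q\le q_1$, which is finite. Since $V_q=\int_0^pV_{pq}\dd p'$, we have $|V_q|\le C_0pq^{-2}S$ in this region. Integration from $q=Mp$ yields $S\le CP^{(m-1)/2}+S/2$. As $q_1$ is arbitrary, this proves \eqref{Vb}. The first bound in \eqref{vb} follows since $p/r\simeq\ee^{-2y}$ for $y\ge1$.

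For $q\ge2Mp$ and $q'\in[Mp,2Mp]$, the equation gives $|V_p(p,q)-V_p(p,q')|\lesssim p^{(m-3)/2}$. We average over $q'$ and use the energy bound to get
\[
\int_{P/\ee}^P\ \sup_{q\ge2Mp}|pV_p|^2\,\frac{\mathrm dp}p\lesssim P^{m-1}.
\]
Since $\pd_\tau=q\pd_q+p\pd_p$ and $\pd_y=q\pd_q-p\pd_p$, it follows that $\int_{\tau-1}^\tau(v_\tau^2+v_y^2)\dd\tau'\lesssim\ee^{-2(m-1)y}$ whenever $\ee^{2y}\ge2M$. The remaining range of $y$ is covered directly by the energy bound.
\end{proof}

\subsection{Coercivity}
For $\eps\ge0$, put
\[
\mathfrak q_\eps(v)=\int\Big(v_y^2+1_{y>\eps}\frac{g'(u^*)}{\sinh^2y}v^2\Big)\dd\mu .
\]
\begin{lemma}\label{L:coer}
There is a $c>0$ such that $\mathfrak q_\eps(v)\ge c\int v_y^2\dd\mu$ for all small $\eps\ge0$ and all $v\in H^1(\mathrm d\mu)$.
\end{lemma}
\begin{proof}
Write $\zeta=\ee^{-\tau}\zeta_0(y)$. By the linearization of \eqref{hyp}, $\zeta_0$ solves the eigenvalue equation of the form $\mathfrak q_0$ with parameter $m-2$. It has no zeros, so for test functions
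\[
\mathfrak q_0(v)=(m-2)\int v^2\dd\mu+\int\zeta_0^2\,\big((v/\zeta_0)_y\big)^2\dd\mu .
\]
By density and \eqref{Hardy}, $\mathfrak q_0(v)\ge(m-2)\int v^2\dd\mu$ on $H^1(\mathrm d\mu)$.

If the lemma fails, there are $\eps_j\to0$ and $v_j\rightharpoonup v$ with $\int(v_j)_y^2\dd\mu=1$ and $\limsup\mathfrak q_{\eps_j}(v_j)\le0$. The negative part of $g'(u^*)\sinh^{-2}y$ vanishes near $0$ and decays at infinity, so its contribution converges. Fatou's lemma gives $\mathfrak q_0(v)\le0$, hence $v=0$. But then $\liminf\mathfrak q_{\eps_j}(v_j)\ge1$, a contradiction.
\end{proof}

\subsection{Rigidity of the expanding profile}
\begin{lemma}\label{L:rigid}
Let $m\ge4$. Let $f(y)$ be a stationary solution of \eqref{hyp} on $(0,\infty)$ with $\int_0^1(f_y^2+y^{-2}G(f))\dd\mu<\infty$ and $f-u^*\to0$ as $y\to\infty$. Then $f=u^*$.
\end{lemma}
\begin{proof}
We use the variables
\[
\begin{array}{llll}
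\eta=f-\frac{3\pi}2,&\eta_0=\frac\pi2,&P(\eta)=\frac{m-1}2\sin^2\eta&\text{for wave maps},\\[3pt]
\eta=1-f,&\eta_0=1,&P(\eta)=\frac m4(2\eta^2-\eta^4)&\text{for Yang-Mills}.
\end{array}
\]
A dot denotes $\sinh y\,\pd_y$, the derivative with respect to $\log\tanh(y/2)\in(-\infty,0)$. Then
\[
\ddot\eta+(m-2)\cosh y\;\dot\eta+P'(\eta)=0 .
\]
Let $\eta_*$ correspond to $u^*$. It takes values in $(0,\eta_0)$, and $\eta,\eta_*$ have the same limit $\eta_\infty>0$. Explicitly, $\sin\eta_\infty=\frac{m-3}{m-1}\ge\frac13$ for wave maps and $\eta_\infty=1-\frac1{\alpha+\beta}>\frac27$ for Yang-Mills.

\emph{A priori bounds.} The function $\sinh^{m-2}y\,(\frac12\dot\eta^2-G(f))$ has the dot derivative
\[
-(m-2)\cosh y\sinh^{m-2}y\,\big(\tfrac12\dot\eta^2+G(f)\big).
\]
By finiteness of the energy, it tends to zero along a sequence $y\to0$. Since $f$ is not identically a zero of $G$, it follows that $\frac12\dot\eta^2<G(f)$ everywhere. Hence $|\eta|<\eta_0$ and $\dot\eta$ is bounded. Integrating the equation from $-\infty$ and using $\cosh y\ge1$ gives
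\[
|\dot\eta|\le\nu:=\frac{\max_{[-\eta_0,\eta_0]}|P'|}{m-2}.
\]
Here $\nu^2\le\frac9{16}$ for wave maps and $\nu^2\le\frac{16}{27}$ for Yang-Mills.

\emph{Positivity.} Suppose that $\eta$ has a zero, and consider the last one. There $0<\dot\eta\le\nu$. As long as $\dot\eta\ge0$ afterwards, the equation gives
\[
\Big((\dot\eta+(m-2)\eta)^2+2P(\eta)\Big)^{\textstyle\cdot}\le-2(m-2)\eta P'(\eta)\le0 ,
\]
and thus $(m-2)^2\eta^2+2P(\eta)\le\nu^2$. Every critical point with $0<\eta<\eta_0$ is a strict maximum, so $\eta$ decreases after the first such point. Therefore
\[
(m-2)^2\eta_\infty^2+2P(\eta_\infty)\le\nu^2 .
\]
The left-hand side is at least $\frac79$ for wave maps and at least $8(\frac27)^2-2(\frac27)^4>0.63$ for Yang-Mills. This is a contradiction, so $\eta>0$.

\emph{Uniqueness.} We use the sublinearity argument of \cite{BO}. Let $h=\eta/\eta_*$ and $\mathcal W=\sinh^{m-1}y\;\eta_*^2h_y$. Then $\mathcal W(0+)=0$ and
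\[
\mathcal W_y=\sinh^{m-3}y\;\eta\eta_*\Big(\frac{P'(\eta_*)}{\eta_*}-\frac{P'(\eta)}\eta\Big).
\]
Since $P'(\eta)/\eta$ is strictly decreasing on $(0,\eta_0)$, this has the sign of $h-1$. At the left end of a component of $\{h>1\}$ we have $\mathcal W\ge0$. So $h$ increases on this component and never returns to $1$, contrary to $h(\infty)=1$. The set $\{h<1\}$ is empty for the same reason.
\end{proof}

\section{The free wave flow}\label{AppB}
\begin{lemma}\label{L:mellin}
Let $k\ge0$ and $k-\frac d2<c<\frac d2$. For radial Schwartz functions $\phi=r^{-\ell}w$ on $\RR^d$,
\[
\big\||x|^c|\nabla|^k\phi\big\|_{L^2(\RR^d)}\simeq\|r^{s+c-k}w\|_{\sH^k}.
\]
\end{lemma}
\begin{proof}
Let $\mathcal M\phi(z)=\int_0^\infty r^{z-1}\phi\dd r$ be the Mellin transform. For $0<\operatorname{Re}z<d-k$, the formula for the Fourier transform of powers of $|x|$ gives
\[
\mathcal M(|\nabla|^k\phi)(z+k)=2^k\,\frac{\Gamma(\frac{z+k}2)\,\Gamma(\frac{d-z}2)}{\Gamma(\frac z2)\,\Gamma(\frac{d-z-k}2)}\,\mathcal M\phi(z),
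\]
where $\Gamma$ is Euler's function. The line $\operatorname{Re}z=\frac d2+c-k$ lies in this strip. On it, the factor has no zeros or poles, and its modulus is comparable to $(1+|z|)^k$ by Stirling's formula. Plancherel's theorem and $\frac d2-\ell=s$ give the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:free}]
We follow the standard route from resolvent bounds to smoothing estimates, see \cite{BPST,DAn}. By T.~Kato and K.~Yajima \cite{KY}, for $d\ge3$,
\[
\sup_{z\in\mathbb C\setminus[0,\infty)}\big\||x|^{-1}(-\Delta-z)^{-1}|x|^{-1}\big\|_{L^2\to L^2}<\infty .
\]
Let $\phi$ be the retarded solution of $\phi_{tt}-\Delta\phi=F$. Plancherel's theorem in time, applied to $\ee^{-\eps t}\phi$ with $\eps\to0$, gives
\begin{equation}\label{ret}
\big\||x|^{-1}\phi\big\|_{L^2(\RR^{1+d})}\lesssim\big\||x|F\big\|_{L^2(\RR^{1+d})}.
\end{equation}
The same holds for the advanced solution. We subtract the two and split into positive and negative time frequencies. This gives the same bound for $\int|\nabla|^{-1}\ee^{\pm i(t-t')|\nabla|}F(t')\dd t'$. By the $TT^*$ argument,
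\[
\big\||x|^{-1}\ee^{\pm it|\nabla|}f\big\|_{L^2(\RR^{1+d})}\lesssim\|f\|_{\dot H^{1/2}},\qquad
\Big\|\int\ee^{\pm it|\nabla|}F(t)\dd t\Big\|_{\dot H^{-1/2}}\lesssim\big\||x|F\big\|_{L^2(\RR^{1+d})}.
\]
Now commute with $|\nabla|^{\sigma+b}$. Lemma \ref{L:mellin} applies with $k=\sigma+b$ and $c=\pm1$, because $b<\ell-\frac12$. It gives
\[
\big\||x|^{-1}|\nabla|^{\sigma+b}(r^{-\ell}w)\big\|_{L^2}\simeq\|w\|_{Y^b},\qquad
\big\||x|\,|\nabla|^{\sigma+b}(r^{-\ell-2}h)\big\|_{L^2}\simeq\|h\|_{Y^b}.
\]
This proves the estimates for test functions, and hence in general by density. Continuity and the existence of the limit follow by applying them to $1_Ih$ for intervals $I$.
\end{proof}

\end{document}
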